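\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\LE}{\mathbf{LE}}
\newcommand{\Es}{\mathrm{Es}}
\newcommand{\A}{\mathcal A}
\newcommand{\C}{\mathcal C}
\newcommand{\G}{\mathcal G}
\newcommand{\Ot}{\widetilde O}
\newcommand{\eps}{\epsilon_\tau}

\title{Logarithmic corrections to all orders for\\ four dimensional loop-erased random walk}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

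\begin{abstract}
Lawler, Sun and Wu showed that the escape probability of loop-erased random walk on $\Z^4$ converges after multiplication by $(\log n)^{1/3}$. We prove that each of its positive moments has an asymptotic expansion to all orders in $1/\log n$, with coefficients that are polynomials in $\log\log n$, and we compute the leading correction. There are two applications. We prove the two-loop correction to the length of the loop-erased walk predicted by Fedorenko, Le Doussal and Wiese. We also show that the renormalized escape probability approaches its limit at the exact rate $(\log n)^{-1/2}$, with Gaussian relative fluctuations.
\end{abstract}

\section{Introduction}

Four is the critical dimension for loop-erased random walk (LERW). The scaling limit is Brownian motion \cite{L86}, but only a fraction of order $(\log n)^{-1/3}$ of the steps survives the erasure \cite{L95}. This fraction is governed by the escape probability, the chance that an independent simple random walk (SRW) avoids the LERW. Lawler, Sun and Wu \cite{LSW} found its first order asymptotics. Later work on the four dimensional uniform spanning tree \cite{HS,Liu} and on the capacity of LERW \cite{Mar} also works at the leading logarithmic order. Field theory predicts more. Fedorenko, Le Doussal and Wiese \cite{FLW} obtained a universal relative correction of order $\log\log n/\log n$ from a two-loop calculation, and simulations agree with it closely \cite{Gra}. The relevant theory is the $O(-2)$ model \cite{WF,HSh}. To our knowledge, no correction beyond the leading asymptotics has been proved. In this paper we establish the expansion to every order and confirm the two-loop term.

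Section~\ref{s:results} contains the main results, Theorems~\ref{t:mom} and~\ref{t:three}, and Section~\ref{s:outline} describes the method. The applications to the length and to the fluctuations are stated in Sections~\ref{s:length} and~\ref{s:fluct}.

\subsection{Escape probability of LERW}\label{s:results}

Let $S,W,W^1,W^2,\dots$ be independent SRWs on $\Z^4$ started at the origin. Write $\LE$ for chronological loop erasure and $\eta=\LE(S[0,\infty))$. For $\tau>0$ put
\begin{align*}
Z_\tau&=\P\{W[1,e^\tau]\cap\eta=\emptyset\mid S\},\qquad X_n=(\log n)^{1/3}Z_{2\log n},\\
p(\tau)&=\P\{(W^1[1,e^\tau]\cup W^2[1,e^\tau])\cap\eta=\emptyset,\ W^3[0,e^\tau]\cap\eta=\{0\}\}.
\end{align*}
Theorems 1.1 and 1.2 of \cite{LSW} state that
\begin{equation}\label{e:LSW}
X_n\to X_\infty\ \text{ a.s.\ and in every }L^r,\qquad (\log n)\,p(2\log n)\to\frac{\pi^2}{24},
\end{equation}
where $X_\infty$ is not a.s.\ zero.

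Say that a sequence $u_n$ has a \emph{complete expansion} if there are polynomials $P_j$, of degree at most $j$, such that for every $M$
\[
u_n=1+\sum_{j=1}^M\frac{P_j(\log\log n)}{(\log n)^j}+O\Big(\Big(\frac{\log\log n}{\log n}\Big)^{M+1}\Big).
\]

\begin{theorem}\label{t:mom}
There is $\kappa\in\R$ such that, for every real $r>0$, the sequence $\E[X_n^r]/\E[X_\infty^r]$ has a complete expansion with
\[
P_1(x)=\frac{2r}{9}\,x+\frac{r\kappa}{3}+\frac{r(3-r)}{18}.
\]
\end{theorem}

\begin{theorem}\label{t:three}
The sequence $\frac{24}{\pi^2}(\log n)\,p(2\log n)$ has a complete expansion with $P_1(x)=\frac23x+\kappa$, for the same $\kappa$.
\end{theorem}

\begin{remark}
The expansions are asymptotic, and we make no claim that the series converge. We do not evaluate $\kappa$ or $\E[X_\infty^r]$. All the other coefficients are determined by $\kappa$ and by integrals that make no reference to the lattice.
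\end{remark}

\subsection{Outline of the proof}\label{s:outline}

Both theorems follow from a statement in which the expansion parameter is the three-walk probability itself. Let
\[
g=g(\tau)=\frac4{\pi^2}\,p(\tau),\qquad F_r(\tau)=\E[Z_\tau^r].
\]

\begin{theorem}\label{t:main}
There are real numbers $c_*,\psi_1,\psi_2,\dots$ and polynomials $q_j$, with $\deg q_j\le j+1$, $q_j(0)=0$ and $q_1(r)=r(3-r)/3$, such that for all $M\ge1$ and $r>0$,
\begin{gather}
\frac1{3g}-\frac43\log g+\sum_{j=1}^M\psi_jg^j=\tau+c_*+O(\tau^{-M-1}),\label{e:main1}\\
F_r(\tau)=\E[X_\infty^r]\,(6g)^{r/3}\exp\Big\{\sum_{j=1}^Mq_j(r)g^j+O(\tau^{-M-1})\Big\}.\label{e:main2}
\end{gather}
\end{theorem}

Equation \eqref{e:main1} says that, to all orders, $g$ follows an autonomous flow $g'=-3g^2+12g^3+\cdots$.

In Section~\ref{s:block} we consider walks indexed by the edges of a finite graph, subject to constraints that the loop erasure of one walk avoid part of another. We relax each constraint until it involves only short pieces next to a vertex. The relaxed probability factorizes over the vertices. The error is an intersection event, and decomposing it at a first intersection point gives a graph with one more vertex. The new vertex carries a factor $p$, and the sum over its location costs only a power of $\log\tau$. The class of graphs is closed under this step if the constraints are relaxed in the right order and on suitably nested scales. The step can therefore be repeated any number of times.

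The resulting coefficients depend on the cutoff scales, but one choice of cutoffs serves a whole dyadic block of values of $\tau$. In Section~\ref{s:all} we compare overlapping blocks, which forces the coefficients to converge. Thus no combinatorial proof of renormalizability is needed. Section~\ref{s:coef} evaluates the first two coefficients, and Section~\ref{s:real} passes from integer to real $r$ by interpolation.

The decomposition at a first intersection point is the one used, once, in \cite[Section 5]{LSW}. Repeated inclusion--exclusion of avoidance constraints is familiar from the lace expansion \cite{BS}. Renormalization arguments for intersections of SRWs appear in \cite{Aiz,FF}, and a perturbative treatment in \cite{Dup}. The rigorous renormalization group for weakly self-avoiding walk \cite{BBS} requires a small coupling constant. Here \eqref{e:LSW} supplies the small parameter.

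\subsection{The length of LERW}\label{s:length}

Let $|\LE(\omega)|$ be the number of vertices of $\LE(\omega)$.

\begin{theorem}\label{t:length}
We have
\[
\E\,|\LE(S[0,n^2])|=\E[X_\infty]\,\frac{n^2}{(\log n)^{1/3}}\Big[1+\frac{2\log\log n}{9\log n}+O\Big(\frac1{\log n}\Big)\Big],
\]
and the factor in brackets has a complete expansion.
\end{theorem}

This is the formula predicted in \cite{FLW} for the length at spatial scale $n$. Our derivation of the coefficient $2/9$ is independent of theirs.

\subsection{Fluctuations of the escape probability}\label{s:fluct}

The next result gives the exact rate in the first limit of \eqref{e:LSW}.

\begin{theorem}\label{t:clt}
Let $\G$ be a standard normal variable independent of $S$. Then, in distribution and jointly with $S$,
\[
3\sqrt{\log n}\,(X_n-X_\infty)\longrightarrow X_\infty\,\G .
\]
Moreover $\E|X_n-X_\infty|^r\sim(9\log n)^{-r/2}\,\E[X_\infty^r]\,\E|\G|^r$ for every $r>0$.
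\end{theorem}

\section{Preliminaries}

\subsection{Basic notation}

Throughout, $\tau$ is large, $N=e^\tau$, and times are rounded to integers. We write $\Ot(x)$ for a quantity that is $O(x\log^C\tau)$ for some $C$. A quantity is \emph{negligible} if it is $O(\tau^{-A})$ for every $A$, and $\eps$ denotes such a quantity. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

The $l$th \emph{block} is $[2^l,2^{l+2}]$. For $\tau$ in this block and real $a\ge2$, set
\[
\delta_a=\exp(-l^a),\qquad N_a=\delta_aN .
\]
Then $N_a=N^{1-o(1)}$, $\delta_a$ is negligible, and so is $\delta_b/\delta_a$ whenever $b>a$.

For a finite path $\omega=\omega[0,T]$, let $\Lambda(\omega)$ be the set of vertices of $\LE(\omega)$ other than its endpoints. A time $u$ is a \emph{cut time} if $\omega[0,u]\cap\omega[u+1,T]=\emptyset$. In that case $\LE(\omega)$ is $\LE(\omega[0,u])$ followed by $\LE(\omega[u+1,T])$. Also, $s$ is the time of the last visit to a vertex of $\LE(\omega)$ if and only if
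\begin{equation}\label{e:last}
\LE(\omega[0,s])\cap\omega[s+1,T]=\emptyset ,
\end{equation}
and then $\LE(\omega)$ is the concatenation of $\LE(\omega[0,s])$ and $\LE(\omega[s,T])$.

\subsection{Estimates for SRW and LERW}

By \eqref{e:LSW} and monotonicity in $\tau$,
\begin{equation}\label{e:apriori}
g(\tau)\sim\frac1{3\tau},\qquad F_r(\tau)\sim\E[X_\infty^r]\,(2/\tau)^{r/3}.
\end{equation}
We use three further published results.
\begin{itemize}
\item[(K1)] For fixed $T$, the reversal of $\LE(S[0,T])$, translated to start at $0$, has the law of $\LE(S[0,T])$ \cite[Lemma 7.2.1]{L91}.
\item[(K2)] The probability that $S[0,\infty)$ has no cut time in $[m,2m]$ is at most $C/\log m$ \cite[Section 2.3]{LSW}.
\item[(K3)] Let $\sigma_j$ be the exit time of $W$ from the ball of radius $e^j$, and $\Es(j)=\P\{W[1,\sigma_j]\cap\eta=\emptyset\mid S\}$. Outside an event whose probability decays faster than every power of $j$, either $\Es(j)<2^{-j/4}$, or $\Es(j+i)\ge(1-Ci\,j^{-1}\log^2j)\,\Es(j)$ for all $i\ge1$ \cite[Section 3.1]{LSW}.
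\end{itemize}

\begin{lemma}\label{l:slow}
Fix $A$ and $K$, and let $\tau_0=\tau-2\log^K\tau$. W.o.p., either $Z_{\tau_0}\le\tau^{-A}$ or $Z_{\tau+1}\ge(1-\Ot(1/\tau))Z_{\tau_0}$.
\end{lemma}

\begin{proof}
Let $j=\lfloor\tau_0/2-\log^2\tau\rfloor$ and $j'=\lceil\tau/2+\log^2\tau\rceil$. Standard exit time bounds give $\sigma_j\le e^{\tau_0}$ and $\sigma_{j'}\ge e^{\tau+1}$ w.o.p. Hence $Z_{\tau_0}\le\Es(j)+\eps$ and $Z_{\tau+1}\ge\Es(j')-\eps$. Now apply (K3).
\end{proof}

\begin{lemma}\label{l:cut}
Let $m\ge\sqrt N$ and $m'\ge me^{l^2/2}$. W.o.p., $S[0,\infty)$ has a cut time $u\in[m,m')$ with $W[0,m]\cap S[u,\infty)=\emptyset$. On this event $W[0,m]\cap\LE(S[0,T])$ is the same for all $T\in[m',\infty]$.
\end{lemma}

\begin{proof}
Fix $j$, and let $\theta=\exp(l^2/8j)$ and $m_i=m\theta^{3i}$ for $1\le i\le j$. The events that $S[m_i/\theta,m_i\theta]$ has no cut time in $[m_i,2m_i]$ are independent. By (K2), all of them occur with probability at most $(C/\tau)^j$. Since $\sup_x\P\{S_t=x\}\le Ct^{-2}$, a first moment bound shows that the sets
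\[
S[0,m_i/\theta]\cap S[m_i,\infty),\qquad S[0,2m_i]\cap S[m_i\theta,\infty),\qquad W[0,m]\cap S[m_1,\infty)
\]
are all empty except with the negligible probability $O(1/\theta)$. In that case a cut time of one of the pieces is a time $u$ as required. Since $j$ is arbitrary, the lemma follows.
\end{proof}

\subsection{Walks indexed by a graph}

Let $G$ be a finite connected directed multigraph with a root $o$, whose edges $e$ have positive integer \emph{durations} $T_e$. Constants may depend on the number of edges. Divide each edge $e$ into $T_e$ unit steps, and call the vertices of the subdivided graph \emph{points}. Let $d$ and $R$ be the distance and the effective resistance between points. Spheres contain a bounded number of points, so the Nash-Williams inequality gives $R\ge cd$.

Put independent SRW increments on the unit steps, and let $\C$ be the event that they sum to zero around every cycle. On $\C$ they define a map $\omega$ from points to $\Z^4$ with $\omega(o)=0$. Let $\omega_e$ be its restriction to $e$. Write
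\[
\A(G)=\P(\C),\qquad \P_G=\P(\,\cdot\mid\C),\qquad U(G)=\sum_{\mathcal T}\prod_{e\notin\mathcal T}T_e ,
\]
where $\mathcal T$ runs over spanning trees of $G$. The polynomial $U$ is homogeneous of degree $\nu$, the number of independent cycles. It counts the spanning trees of the subdivided graph. By Kirchhoff's formula, identifying two points $x,y$ multiplies $U$ by $R(x,y)$.

We say that $G$ has \emph{level} $a$ if the subdivided graph is bipartite and $N_a\le T_e\le N/\delta_a$ for all $e$.

\begin{lemma}\label{l:graph}
Suppose that $G$ has level $a$.
\begin{itemize}
\item[(a)] $\A(G)=(8/\pi^2)^\nu\,U(G)^{-2}\,[1+O(N^{-1/4})]$.
\item[(b)] $\P_G\{\omega(x)=\omega(y)\}\le C\,d(x,y)^{-2}$ for all points $x\ne y$.
\item[(c)] Let $b>a$. The joint law under $\P_G$ of the first and last $N_b$ increments of all the edges is within negligible total variation distance of their law under $\P$.
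\end{itemize}
\end{lemma}

\begin{proof}
Fix a spanning tree, and let $Y\in\Z^{4\nu}$ list the sums of the increments around the fundamental cycles. Its covariance is $\frac14\Sigma\otimes I_4$, where $\det\Sigma=U$ and the eigenvalues of $\Sigma$ lie in $[N_a,CN/\delta_a]$. Its characteristic function is $\prod_e\phi(\theta_e)^{T_e}$. Here $\phi$ is the characteristic function of one step, and $\theta_e$ is a signed sum of the $\nu$ cycle variables. For $e$ outside the tree, $\theta_e$ is the variable of the corresponding cycle.

Consider the $2^\nu$ points where each cycle variable equals $0$ or $(\pi,\pi,\pi,\pi)$. At distance more than $N^{-0.49}$ from them, the product is at most $\exp(-N^{0.01})$ in modulus. Within that distance it is, up to sign, a Gaussian function times $1+O(N^{-0.9})$. Fourier inversion therefore gives, for $y$ of the correct parity,
\begin{equation}\label{e:lclt}
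\P\{Y=y\}=2^\nu f_\Sigma(y)+O(N^{-2\nu-1/2}),
\end{equation}
where $f_\Sigma$ is the centred normal density with the covariance of $Y$. Since $f_\Sigma(0)=(4/\pi^2)^\nu U^{-2}=N^{-2\nu+o(1)}$, we get (a).

For (c), fix $b'\in(a,b)$. Given the specified increments, $\C$ requires the cycle sums of the other increments to equal a vector $y$ of the correct parity. By Chebyshev's inequality, $|y|^2\le N_{b'}$ w.o.p.\ under $\P$. For such $y$, \eqref{e:lclt} with the shortened durations shows that the conditional probability of $\C$ is $(1+\eps)\A(G)$. This proves (c).

For (b), let $G'$ be any graph with positive durations. Conditioning on the increments in a spanning tree $\mathcal T$ gives $\A(G')\le C\prod_{e\notin\mathcal T}T_e^{-2}$. The best choice of $\mathcal T$ gives $\A(G')\le CU(G')^{-2}$. Apply this to $G$ with $x$ and $y$ identified. By (a), the probability in (b) is at most $CR(x,y)^{-2}$.
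\end{proof}

Let $\mathbb B(v,m)$ be the set of points within distance $m$ of $v$. Summing (b), we obtain
\begin{equation}\label{e:far}
\P_G\{\omega(\mathbb B(v,m))\cap\omega(\mathbb B(v,m')^c)\neq\emptyset\}\le Cm/m',\qquad 2\le 2m\le m'.
\end{equation}
The next lemma says that loop erasure near a vertex is local.

\begin{lemma}\label{l:local}
Suppose that $G$ has level $a$. Let $\gamma$ be the restriction of $\omega$ to one edge, or to two consecutive edges, whose two ends are distinct vertices. Let $v$ be a vertex, other than the middle one in the second case, and let $B_v=\omega(\mathbb B(v,N_{a+2}))$. The following holds w.o.p.\ under $\P_G$. If $v$ is not an end of $\gamma$, then $\Lambda(\gamma)\cap B_v=\emptyset$. If $v$ is an end, then
\[
\Lambda(\gamma)\cap B_v=\Lambda(\gamma^v)\cap B_v ,
\]
where $\gamma^v$ is the piece of $\gamma$ of duration $N_{a+1}$ next to $v$, with its original orientation.
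\end{lemma}

\begin{proof}
The first case follows from \eqref{e:far}. In the second, choose $a+1<b<b'<a+2$. By Lemmas~\ref{l:cut} and~\ref{l:graph}(c), w.o.p.\ $\gamma^v$ has a cut time at a distance between $N_{b'}$ and $N_b$ from $v$. By \eqref{e:far} with radii $N_b$ and $N_{a+1}$, it is w.o.p.\ a cut time of $\gamma$. The loop erasures of $\gamma$ and $\gamma^v$ then agree on the side of the cut that contains $v$. By \eqref{e:far} with radii $N_{a+2}$ and $N_{b'}$, the other side w.o.p.\ misses $B_v$.
\end{proof}

\section{The expansion on a block of scales}\label{s:block}

\subsection{Weights and diagrams}

Fix an integer $k\ge1$ and let $\Gamma=\eta\setminus\{0\}$. A \emph{weight} is a function $\chi$ of $(S,W^1,\dots,W^k)$ with values in $[0,1]$. It has \emph{depth} $K$ at $\tau$ if it depends only on the first $\exp(\tau-\log^K\tau)$ steps of these walks. This number of steps is at most $N_{K-1}$. Define
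\[
\Phi^\chi(\tau')=\E\big[\chi;\ W^i[0,e^{\tau'}]\cap\Gamma=\emptyset\text{ for }1\le i\le k\big],
\]
and write $\Phi$ when $\chi\equiv1$. All estimates below are uniform in $\chi$.

Let $\chi_i$ be the indicator that $W^i$ does not return to $0$ in its first $\sqrt N$ steps. For $\tau'\ge\tau/2$, up to an error $O(N^{-1/2})$,
\begin{equation}\label{e:weights}
\Phi^\chi(\tau')=\begin{cases}\E[\xi Z_{\tau'}^k]&\text{if }\chi=\xi(S)\,\chi_1\cdots\chi_k,\\ p(\tau')&\text{if }k=3\text{ and }\chi=\chi_1\chi_2.\end{cases}
\end{equation}
Decomposing at the last visit to $0$ gives $Z_\tau\le\P\{W[0,N]\cap\Gamma=\emptyset\mid S\}\le CZ_{\tau-1}+C/N$. Hence, by \eqref{e:apriori},
\begin{equation}\label{e:Phi}
\Phi^\chi(\tau)\le\Phi(\tau)\asymp\tau^{-k/3}.
\end{equation}

A \emph{diagram} $D$ is a graph with durations in which each edge has two distinct ends, together with a linear order on the edges and a set $I_{ef}$ of points of $f$ for each pair $e<f$. We require the following structure. The root has $k+1$ edges, all outgoing. Every other vertex is a leaf or a \emph{crossing}, which has two incoming and two outgoing edges. The smallest edge $e_v$ at a non-leaf vertex $v$ is its \emph{leader}, and the leader of a crossing is incoming.

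The \emph{value} of $D$ is
\[
V(D)=\E\Big[\chi\prod_{v}\chi^v;\ \C,\ \ \Lambda(\omega_e)\cap\omega(I_{ef})=\emptyset\text{ for all }e<f\Big].
\]
Here $\chi$ is evaluated on the edges at the root, taken in order, so that the leader plays the part of $S$. The product is over crossings. The factor $\chi^v$ is the indicator that neither edge leaving $v$ returns to $\omega(v)$ in its first $\sqrt N$ steps.

We call $D$ \emph{$a$-regular} if it has level $a$ and the following holds whenever two edges $e<f$ meet at a vertex $v$. The points of $f$ within distance $N_a$ of $v$ all belong to $I_{ef}$ if $e$ is the leader of $v$, and none of them do otherwise.

In this section the number of edges and the levels are bounded, and the depth of $\chi$ is taken sufficiently large compared with the levels. Each set $I_{ef}$ that occurs is the union of an initial and a final segment of $f$, possibly empty. This form is preserved by all the operations that we perform.

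\subsection{Creating a crossing}

Let $e<f$ and $J\subset I_{ef}$. For a point $s$ of $e$ and a point $t\in J$, define a diagram $D_{s,t}$ by identifying $s$ and $t$ to a new crossing. This cuts $e$ into $e'<e''$ and $f$ into $f'<f''$, where the first piece in time is the smaller one. The pieces take the places of $e$ and $f$ in the order. Each edge or piece must avoid the same points as the edge it came from, with two changes:
\begin{itemize}
\item $J$ is deleted from the set that $e''$ must avoid;
\item $e'$ must in addition avoid all of $e''$.
\end{itemize}
In particular $I_{f'f''}=\emptyset$. The leader of the new crossing is $e'$. At an old vertex, the leader is the adjacent piece of the old leader.

\begin{lemma}\label{l:pinch}
Let $D$ have level $b$. Let $J\subset I_{ef}$ be a union of at most two intervals, with $d(J,e)\ge N_b$. Suppose that for every $\tilde f>f$, all points of $I_{f\tilde f}$ lie within $N_{b+3}$ of the ends of $\tilde f$. Let $D^-$ be $D$ with $J$ deleted from $I_{ef}$. Then
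\[
V(D^-)-V(D)=\sum_{(s,t)\in\Omega}V(D_{s,t})+\eps\A(D),\qquad \sum_{(s,t)\in\Omega}\A(D_{s,t})\le Cl^b\A(D),
\]
where $\Omega$ is the set of $(s,t)$ such that $d(s,t)$ is even, $N_{b+1}\le s\le T_e-N_{b+1}$, and $[t-N_{b+1},t+N_{b+1}]\subset J$.
\end{lemma}

\begin{proof}
By Lemma~\ref{l:graph}(b), $\A(D_{s,t})\le C\A(D)\,d(s,t)^{-2}$. We have
\[
\sum_{t\in J}\sum_{s}d(s,t)^{-2}\le C\sum_{t\in J}d(t,e)^{-1}\le Cl^b ,
\]
which is the second claim. Fixing either $s$ or $t\in J$, the sum of $d(s,t)^{-2}$ over the other variable is at most $C/N_b$. So the pairs outside $\Omega$ contribute at most $C(N_{b+1}/N_b)\A(D)$ to $\sum\A(D_{s,t})$, and may be discarded.

The difference $V(D^-)-V(D)$ is the weighted probability that the constraints of $D^-$ hold and $\Lambda(\omega_e)$ meets $\omega(J)$. On this event let $z$ be the first vertex of $\Lambda(\omega_e)$, in the order of the loop erasure, that lies in $\omega(J)$. Let $s$ be the last time at which $\omega_e$ visits $z$, and let $t$ be the last time in $J$ at which $\omega_f$ visits $z$. By \eqref{e:last}, a given pair $(s,t)$ arises exactly when $\omega(s)=\omega(t)=z$ and
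\begin{itemize}
\item[(i)] $z$ is not an endpoint of $\omega_e$, and $\LE(\omega_{e'})$ is not visited by $\omega_{e''}$ at any positive time;
\item[(ii)] $\Lambda(\omega_{e'})\cap\omega(J)=\emptyset$;
\item[(iii)] $\omega_f$ does not visit $z$ at a time of $J$ later than $t$.
\end{itemize}
In this case $\Lambda(\omega_e)=\Lambda(\omega_{e'})\cup\{z\}\cup\Lambda(\omega_{e''})$.

Fix $(s,t)\in\Omega$ and work under $\P_{D_{s,t}}$. The diagram $D_{s,t}$ has level $b+1$. By \eqref{e:far}, w.o.p.\ no vertex has the same image as a point at distance more than $\sqrt N$ from it. On this event, (i) and (iii) together say that $\Lambda(\omega_{e'})$ avoids $\omega_{e''}$ and that the factor $\chi^v$ of the new crossing equals $1$. Moreover $z$ is not in the image of any set that $e$ must avoid in $D^-$. Thus (i)--(iii) and the constraints of $D^-$ on $\Lambda(\omega_e)$ are equivalent to $\chi^v=1$ and the constraints of $D_{s,t}$ on $\Lambda(\omega_{e'})$ and $\Lambda(\omega_{e''})$.

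It remains to compare $\Lambda(\omega_f)$ with $\Lambda(\omega_{f'})\cup\Lambda(\omega_{f''})$. These sets are tested only against points within $N_{b+3}$ of old vertices. By Lemma~\ref{l:local} at level $b+1$, they agree there w.o.p. All the other constraints and weights are unchanged. So the pair $(s,t)$ contributes $V(D_{s,t})+\eps\A(D_{s,t})$, and we sum over $\Omega$.
\end{proof}

\begin{proposition}\label{p:step}
Let $D$ be $a$-regular, with $m$ edges and $\nu$ crossings. Put $b(e)=a+3i$ if $e$ is the $i$th edge. For $e<f$, let $J_{ef}$ consist of the points of $I_{ef}$ that are farther than $N_{b(e)}$ from both ends of $f$. Let $\Omega_{ef}$ be the set of Lemma~\ref{l:pinch} for $J=J_{ef}$ and $b=b(e)$. Then
\[
V(D)=\A(D)\Big[\Phi^\chi(\tau-l^{b(e_o)})\prod_{v}p(\tau-l^{b(e_v)})+\eps\Big]-\sum_{e<f}\ \sum_{(s,t)\in\Omega_{ef}}V(D^{ef}_{s,t}).
\]
Here $D^{ef}_{s,t}$ is obtained by deleting the sets $J$ of all pairs that precede $(e,f)$ in decreasing lexicographic order, and then creating the crossing $(s,t)$. Each $D^{ef}_{s,t}$ is $(a+3m+1)$-regular. Moreover,
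\begin{equation}\label{e:bounds}
\sum_{e<f}\sum_{\Omega_{ef}}\A(D^{ef}_{s,t})\le l^C\A(D),\qquad 0\le V(D)\le C\tau^{-k/3-\nu}\A(D).
\end{equation}
\end{proposition}

\begin{proof}
Delete the sets $J_{ef}$ one at a time, in decreasing lexicographic order. When we reach $(e,f)$, all pairs $(f,\tilde f)$ have been treated. So each $I_{f\tilde f}$ lies within $N_{b(f)}\le N_{b(e)+3}$ of the ends of $\tilde f$, and Lemma~\ref{l:pinch} applies with $b=b(e)$. This gives the double sum and the first bound in \eqref{e:bounds}.

The diagram $D^{ef}_{s,t}$ has level $b(e)+1$. It inherits regularity at the old vertices, because no deletion touches a point within $N_{a+3m}$ of an old vertex. At the new crossing, $[t-N_{b(e)+1},t+N_{b(e)+1}]\subset J_{ef}$. Hence near that crossing $e'$ must avoid the other three edges, and there is no other constraint among the four. This proves regularity.

Let $D^\circ$ be the diagram that remains after all the deletions. By Lemma~\ref{l:local} and regularity, w.o.p.\ its constraints reduce to one condition at each non-leaf vertex $v$: the set $\Lambda(\omega_{e_v}^v)$ avoids the pieces of duration $N_{b(e_v)}$ next to $v$ of the other edges at $v$. By Lemma~\ref{l:graph}(c), at negligible cost we may treat all pieces of duration $N_{a+1}$ next to vertices as independent SRWs. The expectation then factorizes over the vertices.

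At the root, Lemma~\ref{l:cut} lets us replace $\Lambda(\omega_{e_o}^o)$ by $\Gamma$. The factor is $\Phi^\chi(\tau-l^{b(e_o)})+\eps$. At a crossing $v$ the leader is incoming, and $\chi^v$ does not depend on it. So (K1) and Lemma~\ref{l:cut} let us replace its loop erasure, seen from $v$, by $\Gamma$. The other three pieces, read away from $v$, are independent SRWs. Exactly two of them are forbidden to return to their starting point. By \eqref{e:weights} the factor is $p(\tau-l^{b(e_v)})+\eps$.

This evaluates $V(D^\circ)$. The last bound follows from $V(D)\le V(D^\circ)$, \eqref{e:apriori} and \eqref{e:Phi}.
\end{proof}

\subsection{Iteration}

For $x=(x_0,x_1)\in[\delta_2,\delta_2^{-1}]^2$, let $D_x$ be the following star. It has $k+1$ edges from the root to leaves. The first has duration $x_0N+O(1)$, and the others have duration $x_1N+O(1)$. The first edge must avoid all points of the others, and there are no further constraints. This diagram is $2$-regular. By Lemma~\ref{l:cut},
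\begin{equation}\label{e:star}
V(D_x)=\Phi^\chi(\tau+t)+\eps\qquad\text{for }x=(\delta_2^{-1},e^t),\ 0\le t\le1 .
\end{equation}

\begin{proposition}\label{p:block}
Fix $k\ge1$ and $M\ge0$. There are $K$, a finite index set $\{\alpha\}$, and integers $1\le\nu_\alpha\le M$ and $2\le a_{\alpha,i}\le K$ with the following property. For $\tau$ in the $l$th block and $\chi$ of depth $K$, uniformly in $x$,
\[
V(D_x)=\Phi^\chi(\tau-l^5)+\sum_\alpha c_\alpha(l,x)\,\Phi^\chi(\tau-l^{a_{\alpha,0}})\prod_{i=1}^{\nu_\alpha}g(\tau-l^{a_{\alpha,i}})+\Ot(\tau^{-k/3-M-1}).
\]
The coefficients $c_\alpha(l,x)$ are $O(l^K)$, and they do not depend on $\tau$ or $\chi$.
\end{proposition}

\begin{proof}
Apply Proposition~\ref{p:step} to $D_x$, then to each new diagram, and so on, until the remaining diagrams have $M+1$ crossings. By \eqref{e:bounds} these contribute $\Ot(\tau^{-k/3-M-1})$, and the accumulated errors $\eps\A(D)$ are negligible. The star itself gives $\Phi^\chi(\tau-l^5)$.

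Group the other terms by the sequence $\alpha$ of the $\nu=\nu_\alpha$ pairs of edges at which crossings were created. This sequence determines the ordered graph, the leaders and the levels. It therefore determines the factors $\Phi^\chi$ and $p$. Their coefficient is $(-1)^\nu\sum\A(D)$, the sum being over the times $(s_1,t_1,\dots,s_\nu,t_\nu)$ of the crossings.

Up to rounding, all durations, and all endpoints of the sets $I_{ef}$ and $J_{ef}$, are maxima and minima of boundedly many linear functions of these times and of $x_0N$, $x_1N$ and the $\delta_aN$. The sum is thus over lattice points of $N\Omega_\alpha$. Here $\Omega_\alpha\subset[0,\delta_2^{-1}]^{2\nu}$ is a union of boundedly many polytopes that depends on $l$ and $x$, but not on $N$. Rounding affects only the $N^{2\nu-1+o(1)}$ points near boundedly many hyperplanes. For each $i$ there is also a parity condition on $s_i+t_i$, and these conditions retain a fraction $2^{-\nu}$ of the lattice points.

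The graph has $\nu$ independent cycles. So $U^{-2}$ is homogeneous of degree $-2\nu$, which matches the number of variables. On $\Omega_\alpha$ it and its gradient are at most $N^{o(1)}$. Lemma~\ref{l:graph}(a) now gives
\[
\sum\A(D)=\Big(\frac4{\pi^2}\Big)^{\nu}\int_{\Omega_\alpha}U^{-2}+O(N^{-1/5}).
\]
Take $c_\alpha=(-1)^\nu\int_{\Omega_\alpha}U^{-2}$. The factor $(4/\pi^2)^\nu$ turns each $p$ into $g$, and the bound on $c_\alpha$ follows from \eqref{e:bounds}.
\end{proof}

\section{From blocks to all scales}\label{s:all}

We now remove the dependence of the coefficients on $l$.

\begin{proposition}\label{p:flow}
For each $k\ge1$ there are bounded functions $\gamma_{k,j}$ on $[0,1]$ with the following property. For every $M\ge0$ there is $K$ such that, uniformly in $t\in[0,1]$ and in weights of depth $K$ at $\tau$,
\begin{equation}\label{e:flow}
\Phi^\chi(\tau+t)=\Phi^\chi(\tau)\Big[1+\sum_{j=1}^M\gamma_{k,j}(t)\,g(\tau)^j\Big]+\Ot(\tau^{-k/3-M-1}).
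\end{equation}
The same formula holds with $\Phi^\chi$ replaced by $F_k$, and for $k=3$ with $\Phi^\chi$ replaced by $g$.
\end{proposition}

\begin{proof}
For each $M$, the last sentence follows from \eqref{e:flow} and \eqref{e:weights}. We prove \eqref{e:flow} by induction on $M$, for all $k$ at once.

Apply Proposition~\ref{p:block} to \eqref{e:star} for the values $t$ and $0$, and subtract. The terms $\Phi^\chi(\tau-l^5)$ cancel. For $M=0$ this proves the claim. For $M\ge1$ it expresses $\Phi^\chi(\tau+t)-\Phi^\chi(\tau)$, up to the allowed error, as a sum of terms that each contain at least one factor $g$.

Take the formulas of order $M-1$ for $\Phi^\chi$ and $g$ with $t=1$, invert them as power series in $g$, and iterate $m\le l^C$ times. After increasing $K$, we obtain
\begin{align*}
\Phi^\chi(\tau-m)&=\Phi^\chi(\tau)\,\Pi_{k,m}(g(\tau))+\Ot(\tau^{-k/3-M}),\\
g(\tau-m)&=g(\tau)\,\Pi_{3,m}(g(\tau))+\Ot(\tau^{-1-M}).
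\end{align*}
Here $\Pi_{k,m}$ is a polynomial of degree less than $M$ that does not depend on $\tau$ or $\chi$. Its constant term is $1$, and its $j$th coefficient is $O(m^j)$. The errors of the $m$ steps add up to the stated size, since each step multiplies earlier errors by $1+O(1/\tau)$.

Substitute these formulas in the expression for the difference. The extra factor $g$ gains one order. Thus \eqref{e:flow} holds on the $l$th block with some coefficients $\gamma^{(l)}_j(t)=O(l^C)$ that do not depend on $\tau$ or $\chi$.

Now take $\chi\equiv1$. The points $\tau_i=2^{l+1}(1+i/M)$, $1\le i\le M$, lie in both the $l$th and the $(l+1)$st block. Comparing the two formulas and using \eqref{e:Phi}, we get
\[
\sum_{j=1}^M\big[\gamma^{(l+1)}_j(t)-\gamma^{(l)}_j(t)\big]\,2^{-lj}\,\big(2^lg(\tau_i)\big)^j=O(l^C2^{-l(M+1)}),\qquad 1\le i\le M.
\]
By \eqref{e:apriori}, the numbers $2^lg(\tau_i)$ have distinct nonzero limits. The Vandermonde matrix of this system therefore has a bounded inverse, and
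\[
\gamma^{(l+1)}_j(t)-\gamma^{(l)}_j(t)=O(l^C2^{-l(M+1-j)}).
\]
So $\gamma_j^{(l)}$ converges uniformly to a bounded function $\gamma_{k,j}$, and the difference is $\Ot(\tau^{j-M-1})$. We may replace $\gamma_j^{(l)}$ by $\gamma_{k,j}$ within the allowed error, for every $\chi$. The limits do not depend on $M$, because the coefficients in the expansion of $\Phi(\tau+t)/\Phi(\tau)$ in powers of $g$ are unique.
\end{proof}

\begin{corollary}\label{c:forget}
Fix an integer $k\ge0$ and $A>0$. For all large enough $K$, if $\xi\in[0,1]$ depends only on the first $\exp(\tau-\log^K\tau)$ steps of $S$, then, uniformly in $\xi$ and $\tau'\ge\tau$,
\[
\frac{\E[\xi Z_{\tau'}^k]}{F_k(\tau')}=\frac{\E[\xi Z_{\tau}^k]}{F_k(\tau)}+O(\tau^{-A}).
\]
\end{corollary}

\begin{proof}
The case $k=0$ is trivial. For $k\ge1$, by \eqref{e:weights}, numerator and denominator both satisfy \eqref{e:flow} at every time $\tau''\ge\tau$. A step of size at most one from $\tau''$ changes their ratio by $O((\tau'')^{-M})$. Take $M\ge A+1$ and sum over the steps.
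\end{proof}

\begin{corollary}\label{c:length}
There are real numbers $d_j$ such that for every $M$,
\[
N^{-1}\,\E\,|\LE(S[0,N])|=F_1(\tau)\Big[1+\sum_{j=1}^Md_jg^j+O(\tau^{-M-1})\Big].
\]
\end{corollary}

\begin{proof}
By \eqref{e:last} and (K1),
\[
\E\,|\LE(S[0,N])|=\sum_{j=0}^N\P\{\LE(S[0,j])\cap W[1,N-j]=\emptyset\}.
\]
Take $k=1$ and $\chi=\chi_1$. After division by $N$, the sum equals $\int_{\delta_2}^{1-\delta_2}V(D_{(y,1-y)})\,dy+\eps$. Integrate Proposition~\ref{p:block} over $y$ and subtract the expansion of $\Phi^\chi(\tau)=F_1(\tau)+\eps$. The substitution and the comparison of blocks in the proof of Proposition~\ref{p:flow} apply unchanged. They give the result with error $\Ot(\tau^{-M-1})$. Using one more term removes the logarithms.
\end{proof}

\section{The first two coefficients}\label{s:coef}

\begin{proposition}\label{p:coef}
For $h\in(0,1]$ we have $\gamma_{k,1}(h)=-kh$ and $\gamma_{k,2}(h)=k(k+1)h+O(h^2)$.
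\end{proposition}

\begin{proof}
Fix $h$, take $\chi\equiv1$, and put $L=l^6$. In the star of \eqref{e:star}, lengthen the $k$ short edges from $N$ to $e^hN$ one at a time. At the $i$th step apply Lemma~\ref{l:pinch} with $b=2$. Here $e$ is the long edge, $f$ is the $i$th short edge, and $J=(N,e^hN]$. We obtain $3$-regular diagrams with one crossing.

Measure lengths in units of $N$. In such a diagram, $e'$ and $f'$ run from the root to the crossing and have lengths $s$ and $t\in(1,e^h)$. The edges $e''$ and $f''$ leave the crossing. There are $k-1$ further edges $w$ at the root. The edge $e'$ is the leader of both non-leaf vertices, and it must avoid all other edges. The edge $e''$ must avoid the edges $w$ and the part $[0,1]$ of $f'$.

Apply Proposition~\ref{p:step} to these diagrams, for which $b(e')=6$, and once more to the diagrams that result. Bound those with three crossings by \eqref{e:bounds}. In the terms with two crossings, replace the arguments of $\Phi$ and $p$ by $\tau$, using \eqref{e:flow}. By Lemma~\ref{l:graph}(a) and Kirchhoff's formula,
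\begin{multline}\label{e:second}
\Phi(\tau)-\Phi(\tau+h)=\sum_{i=1}^k\int_1^{e^h}\!\!\int_0^\infty\Big[\Phi(\tau-L)\,g(\tau-L)-\Phi(\tau)g^2\,\mathcal I_i(s,t)\Big]\frac{ds\,dt}{(s+t)^2}\\
+\Ot(\Phi(\tau)g^3).
\end{multline}
Here $\mathcal I_i$ is the sum, over the constrained pairs of edges, of the integral of $R^{-2}$ over the position of the second crossing.

The only cutoff that matters in $\mathcal I_i$ is the following: a point paired with $e'$ stays at distance at least $\delta_6$ from the root and the first crossing. Every other cutoff removes a set of width at most $\delta_6$ on which the relevant distances are at least $\delta_3$, or of width at most $\delta_{b+1}$ on which they are at least $\delta_b$. As in Lemma~\ref{l:pinch}, the effect is negligible. Similarly, we have extended the ranges of $s$ and $t$ to those in \eqref{e:second}, and we may take $e''$ to be infinite. These changes are negligible because $\mathcal I_i$ is bounded by a power of $l$ plus logarithms of the lengths.

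The measure $ds\,dt/(s+t)^2$ in \eqref{e:second} has mass $h$, and the integral of $\mathcal I_i$ is $\Ot(1)$. This proves $\gamma_{k,1}(h)=-kh$. Consequently
\begin{equation}\label{e:shift}
\Phi(\tau-L)\,g(\tau-L)=\Phi(\tau)\,g\,[1+(k+3)Lg+\Ot(g^2)].
\end{equation}

To evaluate $\mathcal I_i$, write $t=e^x$ and divide all lengths by $t$. The measure becomes $dx\,ds/(1+s)^2$ on $[0,h]\times(0,\infty)$. Let $\langle\cdot\rangle$ denote the average with respect to it. The cycle now has length $1+s$. Two of its points that are separated by an arc of length $u$ are at resistance
\[
\rho(u)=\frac{u(1+s-u)}{1+s}.
\]
We use the elementary integrals
\[
\langle\log s\rangle=0,\quad\langle\log(1+s)\rangle=1,\quad\langle\log(1+2s)\rangle=2\log2,\quad\Big\langle\frac{s\log s}{1+s}\Big\rangle=\frac12 .
\]
The substitution $y=1+s-u$ also gives
\begin{align*}
H(z):=\Big\langle\int_0^s\frac{du}{z+\rho(u)}\Big\rangle&=\int_1^\infty\!\!\int_0^\infty\frac{du\,dy}{(u+y)(z(u+y)+uy)}\\
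&=\int_1^\infty\frac{\log(1+y/z)}{y^2}\,dy=\log\Big(1+\frac1z\Big)+\frac{\log(1+z)}z .
\end{align*}
Thus $H(z)=\log(1/z)+1+O(z)$ as $z\to0$, $H(1)=2\log2$, and $H(\infty)=0$.

Suppose an edge hangs from an end of $e'$, and we pair $e'$ with its points at distances between $z_1$ and $z_2$ from that end. This contributes $H(z_1)-H(z_2)$. Up to errors $O(h)+\eps$, the averaged contributions of five of the six kinds of pairs are
\begin{align*}
(e',e''):&\quad H(\delta_6)=L+1,\\
(e',w):&\quad H(\delta_6)-H(1)=L+1-2\log2,\\
(e',f''):&\quad H(\delta_6)-\langle H(e^{h-x}-1)\rangle=L+\langle\log(h-x)\rangle,\\
(e'',w):&\quad\Big\langle\int_0^1\frac{dz}{z+\rho(s)}\Big\rangle=\Big\langle\log\frac{1+2s}s\Big\rangle=2\log2,\\
(e'',f'):&\quad\Big\langle\int_{1-e^{-x}}^1\frac{du}{\rho(u)}\Big\rangle=\Big\langle\log\frac{1+s}{sx}\Big\rangle=1-\langle\log x\rangle .
\end{align*}
For the pair $(e',f')$ we use
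\[
\rho(y)^{-2}=\frac1{y^2}+\frac1{(1+s-y)^2}+\frac2{1+s}\Big(\frac1y+\frac1{1+s-y}\Big)
\]
and the symmetry $y\mapsto1+s-y$. Up to the same errors,
\[
\Big\langle\int_{\delta_6}^{1-\delta_6}\!\!\int_0^s\frac{du\,dz}{\rho(u+z)^2}\Big\rangle
=\Big\langle2L+2\log\frac s{1+s}+4\log(1+s)-\frac{4s\log s}{1+s}\Big\rangle=2L .
\]
There are $k-1$ edges $w$, and $\langle\log(h-x)\rangle=\langle\log x\rangle$. Hence
\[
\langle\mathcal I_i\rangle=(k+3)L+k+1+O(h)+\eps .
\]
Insert this and \eqref{e:shift} in \eqref{e:second}. The terms in $L$ cancel, and
\[
\Phi(\tau+h)/\Phi(\tau)=1-khg+[k(k+1)h+O(h^2)]g^2+\Ot(g^3).\qedhere
\]
\end{proof}

Compose $m$ steps of size $h=1/m$, using $g(\tau+ih)=g-3ihg^2+O(g^3)$. The coefficient of $g^2$ in $\log[F_k(\tau+1)/F_k(\tau)]$ is then $k(k+1)+3k/2+O(1/m)$. Since it does not depend on $m$,
\begin{equation}\label{e:unit}
\log\frac{F_k(\tau+1)}{F_k(\tau)}=-kg+\Big(k^2+\frac{5k}2\Big)g^2+O(g^3),\qquad \log\frac{g(\tau+1)}{g(\tau)}=-3g+\frac{33}2g^2+O(g^3).
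\end{equation}

\section{Real moments and the main theorems}\label{s:real}

\subsection{Interpolation in the exponent}

We need an approximation of $Z_\tau$ that depends only on an early part of $S$. For $K\ge3$ put $\tau_0=\tau-2\log^K\tau$ and
\[
\hat Z=\P\big\{W[1,e^{\tau_0}]\cap\LE(S[0,\exp(\tau-\log^K\tau)])=\emptyset\mid S\big\}.
\]
By Lemma~\ref{l:cut}, $\E|\hat Z-Z_{\tau_0}|$ is negligible. Combine this with Lemma~\ref{l:slow} and the monotonicity of $Z$. For each fixed $A$ we get an event $B\subset\{\hat Z\ge\tau^{-A}\}$, which differs from $\{\hat Z\ge\tau^{-A}\}$ by negligible probability, such that
\begin{equation}\label{e:B}
Z_{\tau+t}/\hat Z=1+\Ot(1/\tau)\quad\text{on }B,\qquad 0\le t\le1 .
\end{equation}
W.o.p., either $B$ occurs or both $\hat Z$ and $Z_\tau$ are at most $2\tau^{-A}$.

\begin{proposition}\label{p:real}
There are polynomials $\beta_j$, with $\deg\beta_j\le j$ and $\beta_j(0)=0$, such that for all $r>0$ and $M\ge1$,
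\[
\log\frac{F_r(\tau+1)}{F_r(\tau)}=\sum_{j=1}^M\beta_j(r)g^j+O(\tau^{-M-1}).
\]
Moreover $\beta_1(r)=-r$ and $\beta_2(r)=r^2+5r/2$.
\end{proposition}

\begin{proof}
Fix $r$ and $M$. Choose $A$ with $Ar\ge M+1+r/3$, and then $K$ large. For $t\in\{0,1\}$ and complex $z$, let
\[
\varphi_t(z)=\E\big[\hat Z^r(Z_{\tau+t}/\hat Z)^z;B\big].
\]
Then $\varphi_t(r)=F_r(\tau+t)[1+O(\tau^{-M-1})]$. By \eqref{e:B}, $|\varphi_t(z)/\varphi_t(0)-1|\le1/2$ on a disc $|z|\le\tau/\log^C\tau$. So $f=\log(\varphi_1/\varphi_0)$ is analytic and bounded on this disc. On bounded sets, $f$ is therefore within $\Ot(\tau^{-M-1})$ of a polynomial of degree $M$. It follows that
\[
f(r)=\sum_{k=0}^M\mathcal L_k(r)f(k)+\Ot(\tau^{-M-1}),
\]
where the $\mathcal L_k$ are the Lagrange polynomials for the nodes $0,\dots,M$.

For each integer $0\le k\le M$, apply Corollary~\ref{c:forget} to
\[
\xi=\tau^{-AM}\hat Z^{r-k}1\{\hat Z\ge\tau^{-A}\},
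\]
with error exponent $AM+M+1+r/3$. This determines how large $K$ must be. We get $f(k)=\log[F_k(\tau+1)/F_k(\tau)]+O(\tau^{-M-1})$.

Proposition~\ref{p:flow} now gives the expansion with error $\Ot(\tau^{-M-1})$. Its coefficients are polynomials in $r$ of degree at most $M$ that vanish at $0$. By uniqueness they do not depend on $M$. Taking $M=j$ bounds the degree of $\beta_j$, and using one more term removes the logarithms from the error. Finally, \eqref{e:unit} identifies $\beta_1$ and $\beta_2$.
\end{proof}

\subsection{Integrating the flow}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Write $g_+=g(\tau+1)$. By Proposition~\ref{p:flow}, $g_+$ has an asymptotic power series in $g$, and
\begin{equation}\label{e:tri}
g_+^j-g^j=-3j\,g^{j+1}+O(g^{j+2}).
\end{equation}
By \eqref{e:unit},
\[
\frac1{3g_+}-\frac1{3g}=1-4g+O(g^2),\qquad -\frac43\log\frac{g_+}g=4g+O(g^2).
\]
Let $\Psi_M(g)$ be the left side of \eqref{e:main1}. Using \eqref{e:tri}, choose $\psi_1,\psi_2,\dots$ in turn so that
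\[
\Psi_M(g_+)-\Psi_M(g)=1+O(\tau^{-M-2})\qquad\text{for all }M.
\]
Summing, $\Psi_M(g(\tau))-\tau$ is within $O(\tau^{-M-1})$ of a function of period one, which does not depend on $M$. Since $\gamma_{3,1}(t)=-3t$, we have $\Psi_M(g(\tau+t))-\Psi_M(g(\tau))\to t$ for $t\in[0,1]$. So the periodic function is constant. This proves \eqref{e:main1}.

By Proposition~\ref{p:real} and \eqref{e:unit}, the unit increment of $\log F_r-\frac r3\log(6g)$ has an asymptotic series in $g$ that starts with $r(r-3)g^2$. The coefficient of $g^j$ is a polynomial in $r$ of degree at most $j$ that vanishes at $0$. Using \eqref{e:tri}, choose $q_1,q_2,\dots$ in turn so that
\[
\log F_r-\frac r3\log(6g)-\sum_{j=1}^Mq_j(r)g^j
\]
has unit increments $O(\tau^{-M-2})$. Then $\deg q_j\le j+1$, $q_j(0)=0$ and $q_1(r)=r(3-r)/3$. By \eqref{e:apriori}, the displayed function tends to $\log\E[X_\infty^r]$. Summing the increments gives \eqref{e:main2}.
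\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:mom}, \ref{t:three} and \ref{t:length}]
Put $\tau=2\log n$, $y=\log\log n/\log n$, $z=1/\log n$ and $u=z/(6g)$. Then $u\to1$, and \eqref{e:main1} becomes
\[
u+\frac23y+\frac z2\Big[\frac43\log(6u)-c_*+\sum_{j=1}^M\psi_j\Big(\frac z{6u}\Big)^j\Big]=1+O(z^{M+2}).
\]
By the implicit function theorem, $u$ is within $O(z^{M+2})$ of a function of $(y,z)$ that is analytic near $(0,0)$. Its Taylor series shows that
\[
1/u=6g\log n=\frac{24}{\pi^2}(\log n)\,p(2\log n)
\]
has a complete expansion. The first polynomial is $\frac23x+\kappa$, with $\kappa=\frac23\log6-c_*/2$. This is Theorem~\ref{t:three}. Substituting in \eqref{e:main2} gives Theorem~\ref{t:mom}. Corollary~\ref{c:length} then gives Theorem~\ref{t:length}.
\end{proof}

\section{Gaussian limit for the fluctuations}

\begin{proof}[Proof of Theorem~\ref{t:clt}]
Let $\tau=2\log n$. Fix an integer $j\ge1$ and a function $\zeta\in[0,1]$ of finitely many steps of $S$. Take $\hat Z$ and $B$ as in Section~\ref{s:real}, with $A$ and $K$ large in terms of $j$. Set
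\[
\hat X=(6g)^{-1/3}\hat Z,\qquad\tilde X=(6g)^{-1/3}Z_\tau .
\]
Both are bounded in every $L^r$. By \eqref{e:B} and Theorem~\ref{t:three}, both are within $\Ot(1/\tau)$ of $X_n$ in $L^{2j}$.

For $0\le k\le j$, apply Corollary~\ref{c:forget} with $\xi=\zeta\hat Z^{j-k}$ and let $\tau'\to\infty$. By \eqref{e:LSW} and \eqref{e:main2},
\[
\E[\zeta\hat X^{j-k}X_\infty^k]=\E[\zeta\hat X^{j-k}\tilde X^k]\,\exp\Big\{-\sum_{i=1}^jq_i(k)g^i\Big\}+O(\tau^{-j-1}).
\]
On the right we may restrict the expectation to $B$, within the same error. On $B$ define
\[
\Theta(z)=(Z_\tau/\hat Z)^z\exp\Big\{-\sum_{i=1}^jq_i(z)g^i\Big\}.
\]
Let $\Delta$ be the forward difference with step one. The binomial theorem gives
\[
\E[\zeta(X_\infty-\hat X)^j]=\E[\zeta\hat X^j\,\Delta^j\Theta(0);B]+O(\tau^{-j-1}).
\]

Recall \eqref{e:B}, and that $q_1(z)=z-z^2/3$ and $\deg q_i\le i+1$. These imply $\Theta(z/\sqrt g)\to e^{z^2/3}$, uniformly on $B$ and on compact subsets of $\mathbb C$. Hence $g^{-j/2}\Delta^j\Theta(0)$ converges uniformly to the $j$th derivative of $e^{z^2/3}$ at $0$, which is $(2/3)^{j/2}\E[\G^j]$. Since $\frac23g\sim1/(9\log n)$, the variables $\Xi_n=3\sqrt{\log n}\,(X_\infty-X_n)$ satisfy
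\begin{equation}\label{e:moments}
\E[\zeta\,\Xi_n^j]\longrightarrow\E[\zeta X_\infty^j]\,\E[\G^j].
\end{equation}

Taking $\zeta=1$ shows that $\Xi_n$ is bounded in every $L^r$. By approximation in $L^2$, \eqref{e:moments} extends to all bounded measurable functions $\zeta$ of $S$. Suppose $\zeta\ge0$ and $X_\infty$ is bounded on $\{\zeta>0\}$. Then the law of $X_\infty\G$ weighted by $\zeta$ is determined by its moments, so the law of $\Xi_n$ weighted by $\zeta$ converges to it. Letting the bound on $X_\infty$ tend to infinity gives convergence jointly with $S$. Since $\G$ is symmetric, the same holds for $-\Xi_n$. The absolute moments converge by uniform integrability.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aiz} M. Aizenman. The intersection of Brownian paths as a case study of a renormalization group method for quantum field theory. \emph{Comm. Math. Phys.} 97 (1985).
\bibitem{BBS} R. Bauerschmidt, D. C. Brydges and G. Slade. Logarithmic correction for the susceptibility of the 4-dimensional weakly self-avoiding walk: a renormalisation group analysis. \emph{Comm. Math. Phys.} 337 (2015).
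\bibitem{BS} D. Brydges and T. Spencer. Self-avoiding walk in 5 or more dimensions. \emph{Comm. Math. Phys.} 97 (1985).
\bibitem{Dup} B. Duplantier. Intersections of random walks. A direct renormalization approach. \emph{Comm. Math. Phys.} 117 (1988).
\bibitem{FLW} A. A. Fedorenko, P. Le Doussal and K. J. Wiese. Field theory conjecture for loop-erased random walks. \emph{J. Stat. Phys.} 133 (2008). arXiv:0803.2357.
\bibitem{FF} G. Felder and J. Fr\"ohlich. Intersection properties of simple random walks: a renormalization group approach. \emph{Comm. Math. Phys.} 97 (1985).
\bibitem{Gra} P. Grassberger. Scaling of loop-erased walks in 2 to 4 dimensions. \emph{J. Stat. Phys.} 136 (2009). arXiv:0905.3440.
\bibitem{HSh} T. Helmuth and A. Shapira. Loop-erased random walk as a spin system observable. \emph{J. Stat. Phys.} 181 (2020).
\bibitem{HS} T. Hutchcroft and P. Sousi. Logarithmic corrections to scaling in the four-dimensional uniform spanning tree. \emph{Comm. Math. Phys.} 401 (2023). arXiv:2010.15830.
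\bibitem{L86} G. F. Lawler. Gaussian behavior of loop-erased self-avoiding random walk in four dimensions. \emph{Duke Math. J.} 53 (1986).
\bibitem{L91} G. F. Lawler. \emph{Intersections of Random Walks}. Birkh\"auser, 1991.
\bibitem{L95} G. F. Lawler. The logarithmic correction for loop-erased walk in four dimensions. \emph{J. Fourier Anal. Appl.}, special issue (1995).
\bibitem{LSW} G. F. Lawler, X. Sun and W. Wu. Four-dimensional loop-erased random walk. \emph{Ann. Probab.} 47 (2019). arXiv:1608.02987.
\bibitem{Liu} R. Liu. Local scaling limit of the four-dimensional uniform spanning tree. arXiv:2611.03582.
\bibitem{Mar} M. Markering. Capacity of loop-erased random walk. arXiv:2411.13505.
\bibitem{WF} K. J. Wiese and A. A. Fedorenko. Field theories for loop-erased random walks. \emph{Nucl. Phys. B} 946 (2019). arXiv:1802.08830.
\end{thebibliography}

\end{document}
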